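\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{corollary}[defn]{Corollary}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\UU}{\mathbb{U}}
\DeclareMathOperator{\eo}{eo}
\DeclareMathOperator{\Iso}{Iso}

\begin{document}
\title[Generic completions and Rosenthal triviality]{The Niemiec groups are the only generic valued Abelian groups, and they are Rosenthal trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22A05, 22A25; Secondary 03E15, 37B05, 43A60, 54H11}
\keywords{Valued Abelian group; generic invariant metric; exotic group; Rosenthal space; tame flow; weakly almost periodic function; Urysohn space}

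\begin{abstract}
We strengthen two theorems of Codenotti and Lupini on Niemiec's groups $\mathbb G_r(N)$. First we determine the completion of every countably infinite Abelian group $\Gamma$ under a generic invariant metric bounded by $r\in\{1,\infty\}$. It is $\mathbb G_r(0)$ if $\Gamma$ is unbounded, and $\mathbb G_r(N)$ if $\Gamma$ has exponent $N$ and contains $\bigoplus_{\mathbb N}\mathbb Z/N\mathbb Z$. In all other cases no isometric isomorphism class is generic, but there is a generic topological group, which we identify. This confirms an expectation of Doucha in full. We then prove that, in any weakly continuous representation of $\mathbb G_r(N)$ on a Banach space, every nontrivial orbit contains an $\ell^1$-sequence. Hence all tame functions on these groups are constant. This answers negatively the question of Glasner and Megrelishvili whether every Polish group is Rosenthal representable, and gives a monothetic group without nonconstant weakly almost periodic functions. The theorem on representations passes to the isometry groups of the Urysohn space and sphere.
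\end{abstract}

\maketitle

\section{Introduction}

Let $r\in\{1,\infty\}$ and $N\in\{0,2,3,\ldots\}$. Extending work of Shkarin \cite{Shkarin}, Niemiec \cite{Niemiec} introduced a complete separable valued Abelian group $\G_r(N)$ which is universal and homogeneous for the finite valued Abelian groups of diameter at most $r$ that are annihilated by $N$. Put $\Gamma_0=\bigoplus_{\N}\mathbb Q/\Z$ and $\Gamma_N=\bigoplus_{\N}\Z/N\Z$ for $N\geq2$. Codenotti and Lupini \cite{CL} recently proved that $\G_r(N)$ is the completion of $\Gamma_N$ under a generic value bounded by $r$, that it is L\'evy and strongly exotic, and that $\G_r(0)$ is generically monothetic. We extend the genericity theorem from $\Gamma_N$ to all countable Abelian groups, and strong exoticness from Hilbert spaces to all \emph{Rosenthal spaces}, that is, Banach spaces with no subspace isomorphic to $\ell^1$. In detail, the results are these.

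\begin{itemize}
\item The generic completion of \emph{every} unbounded countable Abelian group, for instance of $\Z$, is isometrically isomorphic to $\G_r(0)$. The generic completion of every countable Abelian group of exponent $N\geq2$ containing $\Gamma_N$ is isometrically isomorphic to $\G_r(N)$ (Theorem \ref{thm:generic}). For $r=\infty$, Doucha had shown that a generic completion exists when $\Gamma\cong\bigoplus_{\N}\Gamma$, and had identified it for $\Gamma_0$ \cite[Theorem 0.2 and Corollary 3.17]{Doucha}. The groups covered here are exactly the nontrivial ones for which Melleray and Tsankov proved generic extreme amenability \cite[Theorem 6.4]{MT}.

\item For all other countably infinite Abelian groups, each isometric isomorphism class of completions is meager. There is nevertheless a generic completion up to topological isomorphism, namely an explicit group containing some $\G_r(N)$ with finite index (Theorem \ref{thm:remaining}). Thus the groups $\G_r(N)$ are the only nontrivial generic valued Abelian groups. This was expected by Doucha \cite[Remark 3.16]{Doucha} and left open in \cite[Remark 3.3]{CL}.

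\item The groups $\G_r(N)$ are \emph{$\ell^1$-exotic}: in a weakly continuous representation on any Banach space, uniformly bounded or not, the orbit of every vector that is not fixed contains a sequence equivalent to the unit vector basis of $\ell^1$ (Theorem \ref{thm:exotic}). In particular they are Rosenthal trivial, that is, they have no nontrivial continuous isometric representation on a Rosenthal space. The Hilbert space case of the theorem is \cite[Theorem 4.5]{CL}. In the opposite direction, $\G_r(N)$ acts faithfully on a Banach space all of whose infinite-dimensional closed subspaces contain $\ell^1$ (Remark \ref{rem:sharp}).

\item Consequently all tame functions on $\G_r(N)$, and so all weakly almost periodic ones, are constant (Corollary \ref{cor:tame}). This settles two problems. Glasner and Megrelishvili asked whether every Polish group embeds in the linear isometry group of a Rosenthal space \cite[Question 7.10]{GMaffine}; see also \cite[Question 7.6]{GMmore}. The answer is no. A question recorded in \cite{Uspenskij} asks whether a nontrivial Abelian topological group can have a one-point weakly almost periodic compactification. The answer is yes. The monothetic group $\G_r(0)$ serves in both cases. The closest earlier results we know are that the non-Abelian group $\mathrm{Homeo}_+[0,1]$ has only trivial isometric representations on reflexive spaces \cite{Megrelishvili} and on Asplund spaces \cite{GMnew}, although it is Rosenthal representable, and that the additive group of $c_0$ is not reflexively representable \cite{FG}.

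\item The isometry groups of the Urysohn space $\UU_\infty$ and the Urysohn sphere $\UU_1$ are $\ell^1$-exotic as well (Theorem \ref{thm:iso}), so their tame functions are constant. Ibarluc\'ia \cite{Ibarlucia} had proved this for the Roelcke uniformly continuous tame functions on $\Iso(\UU_1)$.
\end{itemize}

Section \ref{sec:prelim} fixes notation and states the results that we quote. Generic completions are classified in Section \ref{sec:generic}. Section \ref{sec:exotic}, whose main theorem does not depend on Section \ref{sec:generic}, treats representations of $\G_r(N)$, and Section \ref{sec:iso} treats the two isometry groups.

\section{Preliminaries}\label{sec:prelim}

A \emph{semivalue} on an Abelian group $G$ is a symmetric subadditive function $q\colon G\to[0,\infty)$ with $q(0)=0$. It is a \emph{value} if it vanishes only at $0$, in which case $q(x-y)$ is an invariant metric. We write $\widehat{(G,q)}$ for the completion. If $q$ is a value and $D>0$, then $\min\{D,q\}$ is a value. For a countable Abelian group $\Gamma$, let $\M_r(\Gamma)$ be the Polish space of values $\lambda\leq r$ on $\Gamma$, with the topology of pointwise convergence. A property is \emph{generic} if it holds on a comeager subset of $\M_r(\Gamma)$. The conditions $q\leq r$ and $NG=0$ are vacuous for $r=\infty$ and $N=0$, respectively.

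Throughout, $r\in\{1,\infty\}$, $N\in\{0,2,3,\ldots\}$, $p$ is the value of $\G_r(N)$, and $T$ is the torsion subgroup of $\G_r(N)$. Until Section \ref{sec:iso} we need only the following part of Niemiec's work.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2(a)]{Niemiec}}]\label{thm:niemiec}
The valued group $\G_r(N)$ is complete and separable, $p\leq r$, $N\G_r(N)=0$, and $T$ is dense. If $(H,q)$ is a countable torsion valued Abelian group with $q\leq r$ and $NH=0$, then every isometric homomorphism from a finite subgroup of $H$ into $\G_r(N)$ extends to an isometric homomorphism $H\to\G_r(N)$.
\end{theorem}

The next lemma uses two constructions from \cite{CL}: the averaged powers in the proof of \cite[Theorem 4.2]{CL}, and the roots of \cite[Lemma 5.1]{CL}, where $d=2$.

\begin{lemma}\label{lem:roots}
Let $a\in T$.
\begin{enumerate}
\item For every $\rho>0$, the element $a$ is a finite sum of elements $a_i\in T$ such that $p\leq\rho$ on $\langle a_i\rangle$.
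\item If $N=0$ and $d\geq1$ is an integer, there is $u\in T$ with $du=a$ and $p(u)\leq p(a)/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $a\neq0$. Let $K=\langle a\rangle$.

(1) Choose an integer $m\geq\max_Kp/\rho$ and give $K^m$ the value $\frac1m\sum_ip(y_i)$. By Theorem \ref{thm:niemiec} there is an isometric homomorphism $K^m\to\G_r(N)$ sending $(a,\ldots,a)$ to $a$. Let $a_i$ be the image of the tuple with $a$ in place $i$ and $0$ elsewhere.

(2) Give $K\oplus\Z$ the value $p(y)+|n|p(a)/d$, which is bounded away from zero on nonzero elements. Give the finite group $H=(K\oplus\Z)/\langle(-a,d)\rangle$ the quotient value, truncated at $r$. Since $p(y-ja)+|j|p(a)\geq p(y)$ for $y\in K$ and $j\in\Z$, the natural map $K\to H$ is isometric. Extend the inclusion of $K$ to an isometric homomorphism $H\to\G_r(0)$, and let $u$ be the image of the class of $(0,1)$.
\end{proof}

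The \emph{essential order} $\eo(\Gamma)$ of an Abelian group $\Gamma$ is the least $n\geq1$ such that $n\Gamma$ is finite, and $0$ if there is no such $n$. Thus $\eo(\Gamma)=0$ exactly when $\Gamma$ is unbounded, and $\eo(\Gamma)=1$ exactly when $\Gamma$ is finite. We write $\Gamma[n]=\{x\in\Gamma\mid nx=0\}$.

\begin{lemma}\label{lem:eo}
Let $\Gamma$ be a countable Abelian group with $\eo(\Gamma)=N\geq2$. Then $\Gamma[N]$ has finite index in $\Gamma$, contains a copy of $\Gamma_N$, and has essential order $N$.
\end{lemma}

\begin{proof}
The quotient $\Gamma/\Gamma[N]\cong N\Gamma$ is finite. By Pr\"ufer's theorem, the bounded group $\Gamma$ is a direct sum of cyclic groups of prime power order, with finitely many orders occurring. Then $N$ is the least common multiple of the orders that occur infinitely often. Hence each maximal prime power divisor of $N$ occurs infinitely often, which gives a copy of $\Gamma_N$. Finally, $n\Gamma_N$ is infinite for $0<n<N$.
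\end{proof}

In the \emph{Banach--Mazur game} on a nonempty topological space $X$, two players alternately choose nonempty open sets $O_1\supseteq W_1\supseteq O_2\supseteq W_2\supseteq\cdots$. A set $Y\subseteq X$ is comeager if the second player has a strategy ensuring $\bigcap_nW_n\subseteq Y$ \cite[Theorem 8.33]{Kechris}.

Banach spaces may be real or complex. An \emph{$\ell^1$-sequence} is a sequence equivalent to the unit vector basis of $\ell^1$.

\begin{theorem}[Rosenthal \cite{Rosenthal}; Dor \cite{Dor} for complex scalars]\label{thm:rosenthal}
Every bounded sequence in a Banach space has a subsequence which is either weakly Cauchy or an $\ell^1$-sequence.
\end{theorem}

\section{The generic completion of a countable Abelian group}\label{sec:generic}

Up to the end of the proof of Theorem \ref{thm:generic}, $\Gamma$ is a countable Abelian group with $\eo(\Gamma)=N$ and $N\Gamma=0$. By Lemma \ref{lem:eo}, this means that either $N=0$ and $\Gamma$ is unbounded, or $\Gamma$ has exponent $N\geq2$ and contains $\Gamma_N$.

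Since $\Gamma$ may be torsion-free, we cannot solve finite extension problems inside $\Gamma$, as is done in \cite{CL}. We use finite quotients of its subgroups instead. A \emph{chart} is a homomorphism $h\colon A\to T$, where $A\leq\Gamma$ is finitely generated. Its range is finite. For a finite set $E\subseteq A$ and $\delta>0$, let
\[
W(h,E,\delta)=\{\lambda\in\M_r(\Gamma)\mid |\lambda(x)-p(h(x))|<\delta\text{ for all }x\in E\}.
\]
This open set is nonempty. Indeed, extend $p\circ h$ to a semivalue $\lambda_0$ on $\Gamma$ by giving it the constant value $\max_{h(A)}p$ outside $A$. The value equal to $\min\{r,\lambda_0+\delta/2\}$ on $\Gamma\setminus\{0\}$ then lies in $W(h,E,\delta)$.

We will obtain an isometric homomorphism with dense range as a pointwise limit of charts. We start with a standard consequence of residual finiteness.

\begin{lemma}\label{lem:finite}
Let $(B,\nu)$ be a finitely generated valued Abelian group with $\nu\leq r$, and let $E\subseteq B$ be finite. There are a finite valued group $(H,q)$ with $q\leq r$ and a surjective homomorphism $\theta\colon B\to H$ such that $q\circ\theta=\nu$ on $E$.
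\end{lemma}

\begin{proof}
We may assume that $0\in E=-E$ and $E\neq\{0\}$. Let $c$ and $D$ be the minimum and maximum of $\nu$ on $E\setminus\{0\}$, and fix an integer $\ell\geq D/c$. Choose a finite quotient $\theta\colon B\to H$ which is injective on the set of sums of at most $\ell$ elements of $E$. With $\inf\varnothing=\infty$, put
\[
q(y)=\min\Big\{D,\ \inf\Big\{\sum_{i=1}^n\nu(e_i)\Bigm| n\geq0,\ e_i\in E\setminus\{0\},\ \theta\Big(\sum_{i=1}^ne_i\Big)=y\Big\}\Big\}.
\]
This is a semivalue with $c\leq q\leq D$ on $H\setminus\{0\}$, and $q(\theta(e))\leq\nu(e)$ for $e\in E$. For the reverse inequality, suppose $\theta(\sum_{i=1}^ne_i)=\theta(e)$. If $n>\ell$, then $\sum\nu(e_i)\geq D\geq\nu(e)$. Otherwise $\sum e_i=e$, and $\sum\nu(e_i)\geq\nu(e)$ by subadditivity.
\end{proof}

The next lemma says that a chart which nearly matches a value on a suitable finite set can be corrected to match it exactly on any finite set. An estimate like \eqref{eq:word} appears in \cite[Section 3]{Doucha}, and the amalgam is of the kind used for Banach spaces in \cite{KS}.

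\begin{lemma}\label{lem:correct}
Let $h\colon A\to T$ be a chart and $S$ a finite generating set of $A$. There is a finite set $E$, with $S\subseteq E\subseteq A$, having the following property. For all $\delta>0$, all $\lambda\in W(h,E,\delta)$ and all finite $F$ with $S\subseteq F\subseteq\Gamma$, there is a chart $h'\colon\langle F\rangle\to T$ such that
\[
p\circ h'=\lambda\text{ on }F,\qquad p(h'(s)-h(s))\leq2\delta\text{ for }s\in S.
\]
\end{lemma}

\begin{proof}
Let $C=h(A)$, choose $m\geq2$ with $mC=0$, and put
\[
E=\{ms\mid s\in S\}\cup\Big\{\sum_{s\in S}t_ss\Bigm| t_s\in\Z,\ |t_s|<m\Big\}.
\]
Fix $\delta,\lambda,F$ as in the statement, and let $|\cdot|_S$ be the word length on $A$. We claim that
\begin{equation}\label{eq:word}
|\lambda(a)-p(h(a))|\leq2\delta|a|_S\qquad(a\in A).
\end{equation}
For $a\neq0$, write $a=\sum n_ss$ with $\sum|n_s|=|a|_S$. Write $n_s=mk_s+t_s$ with $|t_s|<m$ and $|k_s|\leq|n_s|$. Then $y=\sum t_ss$ belongs to $E$ and $h(y)=h(a)$. As $h(ms)=0$, we have $\lambda(ms)<\delta$, so $\lambda(a-y)\leq\delta|a|_S$. Together with $|\lambda(y)-p(h(y))|<\delta$, this proves \eqref{eq:word}.

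On $B=\langle F\rangle\oplus C$ define the semivalue
\[
\nu(x,c)=\min\Big\{r,\ \inf_{a\in A}\big(\lambda(x-a)+p(c+h(a))+2\delta|a|_S\big)\Big\}.
\]
It is a value, since the term with $a=0$ is $\lambda(x)+p(c)$ and all other terms are at least $2\delta$. By \eqref{eq:word}, each term in the infimum for $(x,0)$ is at least $\lambda(x-a)+\lambda(a)\geq\lambda(x)$. Likewise, each term for $(0,c)$ is at least $p(h(a))+p(c+h(a))\geq p(c)$. Taking $a=0$, $a=0$ and $a=s$, respectively, we obtain
\[
\nu(x,0)=\lambda(x),\qquad\nu(0,c)=p(c),\qquad\nu(s,-h(s))\leq2\delta\quad(s\in S).
\]
Apply Lemma \ref{lem:finite} to the finite set
\[
(F\times\{0\})\cup(\{0\}\times C)\cup\{(s,-h(s))\mid s\in S\},
\]
obtaining $\theta\colon B\to(H,q)$. We have $NH=0$, and $c\mapsto\theta(0,c)$ is isometric on $C$. By Theorem \ref{thm:niemiec} there is an isometric homomorphism $\psi\colon H\to T$ with $\psi\theta(0,c)=c$ for $c\in C$. Put $h'(x)=\psi\theta(x,0)$. Then $p\circ h'=\lambda$ on $F$, and $h'(s)-h(s)=\psi\theta(s,-h(s))$ has value at most $2\delta$.
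\end{proof}

The hypothesis on the essential order enters only in the following lemma.

\begin{lemma}\label{lem:dense}
Let $h\colon A\to T$ be a chart, where $A$ is infinite if $\Gamma$ is not a torsion group. Let $F\subseteq A$ be finite, $g\in T$ and $\eta>0$. There are a chart $h'\colon A'\to T$ with $A'\supseteq A$ and an element $\gamma\in A'$ such that
\[
p(h'(x)-h(x))<\eta\text{ for }x\in F,\qquad p(h'(\gamma)-g)<\eta.
\]
\end{lemma}

\begin{proof}
If $N\geq2$, then $A$ is finite, so one of the cyclic summands $\langle\gamma\rangle\cong\Z/N\Z$ of a copy of $\Gamma_N$ in $\Gamma$ meets $A$ trivially. Extend $h$ to $A\oplus\langle\gamma\rangle$ by $h'(\gamma)=g$.

Now let $N=0$, and let $D$ be the maximum of $p$ on the finite group $\langle h(A),g\rangle$. Suppose first that $A$ is infinite. There are a homomorphism $\chi\colon A\to\Z$ and $z\in A$ with $\chi(z)=1$. Choose $d\geq1$ such that $D|\chi(x)|/d<\eta$ for $x\in F$. By Lemma \ref{lem:roots} there is $u\in T$ with $du=g-dh(z)$ and $p(u)\leq D/d$. Take $A'=A$, $h'(x)=h(x)+\chi(x)u$ and $\gamma=dz$, so that $h'(\gamma)=g$.

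Finally, suppose that $A$ is finite. Then $\Gamma/A$ is an unbounded torsion group, so some $\gamma\in\Gamma$ has finite order $d>D/\eta$ modulo $A$. Choose $u\in T$ with $du=h(d\gamma)-dg$ and $p(u)\leq D/d$. Since $d(g+u)=h(d\gamma)$, we can extend $h$ to $\langle A,\gamma\rangle$ by $h'(\gamma)=g+u$.
\end{proof}

\begin{theorem}\label{thm:generic}
Let $\Gamma$ be a countably infinite Abelian group, let $N=\eo(\Gamma)$, and suppose that $N\Gamma=0$, as is automatic when $\Gamma$ is unbounded. For comeager many $\lambda\in\M_r(\Gamma)$, the group $\widehat{(\Gamma,\lambda)}$ is isometrically isomorphic to $\G_r(N)$.
\end{theorem}

\begin{proof}
Enumerate $\Gamma$ as $x_1,x_2,\ldots$, with $x_1$ of infinite order if possible. Let $(g_n)_{n\geq1}$ list a countable dense subset of $T$, each element appearing infinitely often.

We describe a strategy for the second player in the Banach--Mazur game on $\M_r(\Gamma)$. Along with the move $W_n$, the player chooses a chart $h_n$, a finite generating set $S_n$ of its domain, an element $\gamma_n\in S_n$, and a set $E_n\supseteq S_n$ given by Lemma \ref{lem:correct} for $h_n$ and $S_n$. These will satisfy:
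\begin{itemize}
\item[(a)] $S_{n-1}\cup\{x_n\}\subseteq S_n$;
\item[(b)] $p(h_n(s)-h_{n-1}(s))\leq5\cdot2^{-n}$ for $s\in S_{n-1}$;
\item[(c)] $p(h_n(\gamma_n)-g_n)\leq2^{-n}$;
\item[(d)] $W_n\subseteq W(h_n,E_n,2^{-n})$.
\end{itemize}
Start with $S_0=\varnothing$, the zero chart $h_0$ on $\{0\}$, $E_0=\{0\}$ and $W_0=\M_r(\Gamma)$, so that (d) holds for $n=0$.

Suppose that the first player has chosen $O_n\subseteq W_{n-1}$. Pick $\lambda\in O_n$, a finite set $F\supseteq S_{n-1}\cup\{x_n\}$ and $0<\eta\leq2^{-n}$ such that $O_n$ contains every $\mu\in\M_r(\Gamma)$ with $|\mu-\lambda|<2\eta$ on $F$. By (d) and Lemma \ref{lem:correct}, there is a chart $h$ on $\langle F\rangle$ such that $p\circ h=\lambda$ on $F$ and $p(h(s)-h_{n-1}(s))\leq4\cdot2^{-n}$ for $s\in S_{n-1}$.

Since $x_1\in F$, Lemma \ref{lem:dense} applies to $h,F,g_n,\eta$. Let $h_n$ and $\gamma_n$ be the resulting chart and element. Choose a finite generating set $S_n\supseteq F\cup\{\gamma_n\}$ of the domain of $h_n$, then choose $E_n$, and play $W_n=W(h_n,E_n,\eta)$. Conditions (a)--(d) hold. The move is legal because $W_n$ is nonempty and, for $\mu\in W_n$ and $x\in F$,
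\[
|\mu(x)-\lambda(x)|\leq|\mu(x)-p(h_n(x))|+p(h_n(x)-h(x))<2\eta.
\]

Let $\mu\in\bigcap_nW_n$. By (a), (b) and completeness, $h_\infty(x)=\lim_nh_n(x)$ exists for every $x\in\Gamma$, and $h_\infty\colon\Gamma\to\G_r(N)$ is a homomorphism. By (d), $p\circ h_\infty=\mu$. By (b) and (c), $p(h_\infty(\gamma_n)-g_n)\leq6\cdot2^{-n}$, so $h_\infty$ has dense range. It therefore extends to an isometric isomorphism from $\widehat{(\Gamma,\mu)}$ onto $\G_r(N)$.
\end{proof}

For $\Gamma=\Z$ we recover the fact that $\G_r(0)$ is monothetic. More generally, we can list all countable dense subgroups.

\begin{corollary}
A countable Abelian group $\Gamma$ is isomorphic to a dense subgroup of $\G_r(N)$ if and only if $\eo(\Gamma)=N$ and $N\Gamma=0$.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem \ref{thm:generic}. Conversely, $\G_r(N)$ is annihilated by $N$ and contains every finite Abelian group annihilated by $N$, so its essential order is $N$. If $\Gamma$ is a dense subgroup, then $n\Gamma$ is dense in $n\G_r(N)$ for each $n$, so one is finite exactly when the other is.
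\end{proof}

We turn to the groups not covered by Theorem \ref{thm:generic}. For $L\geq1$, call two values $\lambda,\mu$ \emph{$L$-equivalent} on a set if $L^{-1}\lambda\leq\mu\leq L\lambda$ there.

\begin{lemma}\label{lem:change}
Let $A,C$ be subgroups of an Abelian group, with $A$ finite. Let $\lambda\leq r$ and $\mu\leq r$ be values on $A$ and $C$, respectively, which are $L$-equivalent on $A\cap C$. Then $\mu$ extends to a value $\nu\leq r$ on $A+C$ which is $L$-equivalent to $\lambda$ on $A$.
\end{lemma}

\begin{proof}
Let $\nu(x)$ be the minimum of $r$ and the finitely many numbers $L\lambda(a)+\mu(c)$, where $x=a+c$, $a\in A$ and $c\in C$. This is a value, with $\nu\leq\mu$ on $C$ and $\nu\leq L\lambda$ on $A$. If $x\in C$, then $a\in A\cap C$, and $L\lambda(a)+\mu(c)\geq\mu(a)+\mu(c)\geq\mu(x)$. If $x\in A$, then $c\in A\cap C$, and $L\lambda(a)+\mu(c)\geq L^{-1}(\lambda(a)+\lambda(c))\geq L^{-1}\lambda(x)$.
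\end{proof}

The next lemma is a finite form of the topological homogeneity studied in \cite{Niemiec}. We include its short proof.

\begin{lemma}\label{lem:homog}
Every injective homomorphism $\theta$ from a finite subgroup $C\leq\G_r(N)$ into $\G_r(N)$ extends to a topological automorphism of $\G_r(N)$.
\end{lemma}

\begin{proof}
Choose $L$ such that $\theta$ is $L$-bi-Lipschitz. Given a finite subgroup $A\supseteq C$, Lemma \ref{lem:change} extends $p\circ\theta$ to a value $\nu\leq r$ on $A$ which is $L$-equivalent to $p$. By Theorem \ref{thm:niemiec}, $\theta$ extends to an isometric homomorphism on $(A,\nu)$, and this extension is $L$-bi-Lipschitz for $p$. The same argument applies to inverses. A back-and-forth construction along a countable dense subset of $T$ now gives an $L$-bi-Lipschitz isomorphism between dense subgroups, which extends to $\G_r(N)$.
\end{proof}

\begin{theorem}\label{thm:remaining}
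Let $\Gamma$ be a countably infinite Abelian group, let $N=\eo(\Gamma)$, and suppose that $N\Gamma\neq0$.
\begin{enumerate}
\item For every valued group $G$, the set of $\lambda\in\M_r(\Gamma)$ such that $\widehat{(\Gamma,\lambda)}$ is isometrically isomorphic to $G$ is nowhere dense.
\item Fix a finite subgroup $\Phi\leq\Gamma$ with $\Phi+\Gamma[N]=\Gamma$ and an injective homomorphism $\iota\colon\Phi[N]\to\G_r(N)$. For comeager many $\lambda\in\M_r(\Gamma)$, the completion $\widehat{(\Gamma,\lambda)}$ is isomorphic as a topological group to
\[
\big(\G_r(N)\times\Phi\big)\big/\{(\iota(y),-y)\mid y\in\Phi[N]\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Here $N\geq2$ and $\Gamma$ is locally finite, so $\Phi$ and $\iota$ exist by Lemma \ref{lem:eo} and Theorem \ref{thm:niemiec}.

(1) Since $N\Gamma$ is finite, $N\widehat{(\Gamma,\lambda)}=N\Gamma$. Hence the positive number $\max_{N\Gamma}\lambda$ is an invariant of the completion under isometric isomorphism. The level sets of this function of $\lambda$ are closed. They have empty interior because $t\lambda\to\lambda$ in $\M_r(\Gamma)$ as $t\uparrow1$.

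(2) Put $\Delta=\Gamma[N]$. The restriction map $\M_r(\Gamma)\to\M_r(\Delta)$ is continuous, and we claim that it is open. A neighbourhood base at $\lambda$ is given by the sets of values that are $L$-equivalent to $\lambda$ on $A$, where $L>1$ and $A\supseteq\Phi$ is a finite subgroup. By Lemma \ref{lem:change}, the image of such a set contains every $\mu\in\M_r(\Delta)$ that is $L$-equivalent to $\lambda$ on $A\cap\Delta$. This proves the claim.

Preimages of comeager sets under continuous open maps are comeager. Apply Theorem \ref{thm:generic} to $\Delta$, as Lemma \ref{lem:eo} allows. We find that for comeager many $\lambda\in\M_r(\Gamma)$ there is a topological isomorphism $j$ from $\G_r(N)$ onto the closure $\overline\Delta$ of $\Delta$ in $\widehat{(\Gamma,\lambda)}$. By Lemma \ref{lem:homog}, we may compose $j$ with an automorphism to arrange that $j(\iota(y))=y$ for $y\in\Phi[N]$.

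The subgroup $\Phi+\overline\Delta$ is closed and dense, so it is the whole completion. Thus $\overline\Delta$ has finite index and is open. Moreover $\Phi\cap\overline\Delta=\Phi[N]$, since $N\overline\Delta=0$. Therefore $(g,y)\mapsto j(g)+y$ is a continuous open homomorphism from $\G_r(N)\times\Phi$ onto the completion, with kernel $\{(\iota(y),-y)\mid y\in\Phi[N]\}$.
\end{proof}

\begin{remark}
If $\Gamma\cong\bigoplus_\N\Gamma$ is nontrivial, then each $n\Gamma$ is zero or infinite. So Theorem \ref{thm:generic} identifies all the generic completions found in \cite[Theorem 0.2]{Doucha}. The scaling argument in Theorem \ref{thm:remaining}(1) also applies to nontrivial finite groups. The simplest group to which Theorem \ref{thm:remaining} applies is $\Z/4\Z\oplus\Gamma_2$. Its generic completion is obtained from $\G_r(2)$ by adjoining a half of one nonzero element.
\end{remark}

\section{\texorpdfstring{$\G_r(N)$ is $\ell^1$-exotic}{Gr(N) is l1-exotic}}\label{sec:exotic}

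A \emph{weakly continuous representation} of a topological group $G$ on a Banach space $V$ is a homomorphism $\pi$ from $G$ to the group of bounded invertible operators on $V$ such that $g\mapsto\phi(\pi(g)v)$ is continuous for all $v\in V$ and $\phi\in V^*$. Stabilizers of vectors are then closed.

\begin{defn}
A topological group $G$ is \emph{$\ell^1$-exotic} if, in every weakly continuous representation of $G$ on a Banach space, every vector whose orbit contains no $\ell^1$-sequence is fixed by $G$.
\end{defn}

To show that an element $a$ acts trivially, we will compute one iterated limit of a matrix coefficient in two ways, through points near $0$ and through points near $a$. Comparing iterated limits is a familiar obstruction to stability and reflexivity, used by Raynaud \cite{Raynaud}, Kalton \cite{KaltonCoarse}, and Ferri and Galindo \cite{FG}. In our setting limits cannot be interchanged, and we will only pass to subsequences. The combinatorial input is that a clique and an independent set in a graph share at most one vertex. The same fact is behind a lower bound in Vapnik--Chervonenkis theory due to Alon, Hanneke, Holzman and Moran \cite{AHHM}.

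Fix $k\geq1$. For $1\leq j\leq k$ let
\[
I_j=\{(j,n,s_1,\ldots,s_{j-1})\mid n\in\N,\ s_1,\ldots,s_{j-1}\in\{0,1\}^n\},
\]
and let $I$ be the union of these disjoint countable sets. For $\sigma=(\sigma_1,\ldots,\sigma_k)\in(\{0,1\}^\N)^k$ and $n\in\N$, put
\[
u_j(\sigma,n)=(j,n,\sigma_1|_n,\ldots,\sigma_{j-1}|_n)\in I_j,
\]
where $\sigma_i|_n=(\sigma_i(0),\ldots,\sigma_i(n-1))$. Note that $u_j(\sigma,n)$ does not depend on $\sigma_j,\ldots,\sigma_k$. For $c\in\{0,1\}$, let $\mathcal A_c$ be the family of all sets
\[
\{u_1(\sigma,n_1),\ldots,u_k(\sigma,n_k)\}
\]
with $\sigma\in(\{0,1\}^\N)^k$, $n_1<\cdots<n_k$, and $\sigma_j(n_j)=c$ for every $j$. Each of these sets has exactly one point in each $I_j$.

\begin{lemma}\label{lem:intersection}
If $P\in\mathcal A_0$ and $Q\in\mathcal A_1$, then $|P\cap Q|\leq1$.
\end{lemma}

\begin{proof}
Let $P$ be given by $\sigma,(n_j)$ and $Q$ by $\sigma',(n'_j)$. Suppose that they have common points in $I_i$ and $I_j$, where $i<j$. Then $n_i=n'_i<n_j=n'_j$ and $\sigma_i|_{n_j}=\sigma'_i|_{n_j}$. Hence $0=\sigma_i(n_i)=\sigma'_i(n'_i)=1$, a contradiction.
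\end{proof}

\begin{proposition}\label{prop:configuration}
Let $a\in T\setminus\{0\}$, $D=\max_{\langle a\rangle}p$, $\varepsilon>0$ and $k\geq(D/\varepsilon)^2$. There are elements $x_u\in\G_r(N)$, for $u\in I$, such that $p\leq D$ on the subgroup that they generate and
\[
p\Big(\sum_{u\in P}x_u-ca\Big)\leq\varepsilon\qquad\text{for all }c\in\{0,1\}\text{ and }P\in\mathcal A_c.
\]
\end{proposition}

\begin{proof}
Let $m$ be the order of $a$, and put $K=\langle a\rangle$ and $H=K\oplus\bigoplus_{u\in I}(\Z/m\Z)e_u$. Write $e_P=\sum_{u\in P}e_u$, and let
\[
R=\{\pm e_P\mid P\in\mathcal A_0\}\cup\{\pm(e_Q-a)\mid Q\in\mathcal A_1\}.
\]
We claim that if a nonzero element $z\in K$ is a sum of $\ell$ elements of $R$, then $\ell\geq\sqrt k$. Collecting terms, write
\[
z=\sum_{P\in\mathcal P}\alpha_Pe_P+\sum_{Q\in\mathcal Q}\beta_Q(e_Q-a),
\]
with coefficients in $\Z/m\Z$, where $\mathcal P\subseteq\mathcal A_0$ and $\mathcal Q\subseteq\mathcal A_1$ each have at most $\ell$ members. The component in $K$ shows that $\beta=\sum_Q\beta_Q\neq0$. The other components show that
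\[
w:=\sum_{Q\in\mathcal Q}\beta_Qe_Q=-\sum_{P\in\mathcal P}\alpha_Pe_P.
\]
For each $j$, the coordinates of $w$ indexed by $I_j$ add up to $\beta$. Thus the support of $w$ has at least $k$ points. By the two expressions for $w$, each of these points lies in $P\cap Q$ for some $P\in\mathcal P$ and $Q\in\mathcal Q$. Lemma \ref{lem:intersection} gives $k\leq|\mathcal P||\mathcal Q|\leq\ell^2$, proving the claim.

For $z\in H$, let $q(z)$ be the infimum of $D$ and of all the numbers $p(y)+\varepsilon\ell$ such that $y\in K$ and $z-y$ is a sum of $\ell\geq0$ elements of $R$. This is a semivalue. It is a value because, for $z\neq0$, each such representation has $\ell\geq1$ or $y=z$. Clearly $q\leq D\leq r$ on $H$, $q\leq\varepsilon$ on $R$, and $q\leq p$ on $K$. If $z\in K$, then in each representation either $y=z$ or, by the claim, $\varepsilon\ell\geq\varepsilon\sqrt k\geq D\geq p(z)$. Therefore $q=p$ on $K$.

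The group $H$ is countable of exponent $m$, and $NH=0$ because $Na=0$. By Theorem \ref{thm:niemiec}, the inclusion of $K$ extends to an isometric homomorphism $(H,q)\to\G_r(N)$. Let $x_u$ be the image of $e_u$.
\end{proof}

\begin{theorem}\label{thm:exotic}
The group $\G_r(N)$ is $\ell^1$-exotic, for all $r\in\{1,\infty\}$ and $N\in\{0,2,3,\ldots\}$. More precisely, let $\pi$ be a weakly continuous representation of $\G_r(N)$ on a Banach space $V$, and let $v\in V$. If $\pi(U)v$ contains no $\ell^1$-sequence for some neighbourhood $U$ of $0$, then $v$ is fixed by $\G_r(N)$.
\end{theorem}

\begin{proof}
If $g_n\to0$, then $\pi(g_n)w\to w$ weakly for every $w\in V$, so $\sup_n\|\pi(g_n)\|<\infty$ by the uniform boundedness principle. Hence $\pi$ is bounded on a neighbourhood of $0$. Shrinking $U$, we may assume that $U=\{g\mid p(g)\leq\rho\}$ with $\rho>0$, and that $\|\pi(g)\|\leq L$ for $g\in U$.

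By Lemma \ref{lem:roots}(1), the nonzero elements $a\in T$ with $\langle a\rangle\subseteq U$ generate the dense subgroup $T$. It is therefore enough to show that each such $a$ fixes $v$. Let $\phi\in V^*$ and $\eta>0$, and put $f(g)=\phi(\pi(g)v)$. Choose $\varepsilon>0$ such that
\[
|f(g)-f(ca)|\leq\eta\qquad\text{whenever }c\in\{0,1\}\text{ and }p(g-ca)\leq\varepsilon.
\]
Take $k$ and $(x_u)_{u\in I}$ as in Proposition \ref{prop:configuration}. The subgroup $\Lambda$ generated by the $x_u$ is contained in $U$.

We choose $\sigma_1,\ldots,\sigma_k\in\{0,1\}^\N$ recursively. Once $\sigma_1,\ldots,\sigma_{j-1}$ have been chosen, the elements
\[
y_{j,n}=x_{u_j(\sigma,n)}\qquad(n\in\N)
\]
are determined. By Theorem \ref{thm:rosenthal} there is an infinite set $M_j\subseteq\N$ such that $(\pi(y_{j,n})v)_{n\in M_j}$ is weakly Cauchy. Choose $\sigma_j$ so that both sets
\[
M_{j,c}=\{n\in M_j\mid\sigma_j(n)=c\},\qquad c\in\{0,1\},
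\]
are infinite. By the definition of $\mathcal A_c$ and Proposition \ref{prop:configuration},
\begin{equation}\label{eq:near}
|f(y_{1,n_1}+\cdots+y_{k,n_k})-f(ca)|\leq\eta
\end{equation}
whenever $n_1<\cdots<n_k$ and $n_j\in M_{j,c}$ for all $j$.

Let $V_0$ be the linear span of $\pi(\Lambda)v$, a $\pi(\Lambda)$-invariant normed space. Since the group is Abelian, each $w\in V_0$ has the form $Sv$ for a bounded operator $S$ commuting with $\pi(\Lambda)$. Hence $\pi(y_{j,n})w=S\pi(y_{j,n})v$ is weakly Cauchy along $M_j$, in $V$ and so also in $V_0$. The formula
\[
(\Theta_j\psi)(w)=\lim_{n\in M_j}\psi(\pi(y_{j,n})w)\qquad(\psi\in V_0^*,\ w\in V_0)
\]
thus defines an operator $\Theta_j\colon V_0^*\to V_0^*$ of norm at most $L$. Unwinding the definitions, we see that all the limits in
\[
\xi:=\big(\Theta_1\cdots\Theta_k(\phi|_{V_0})\big)(v)=\lim_{n_1\in M_1}\cdots\lim_{n_k\in M_k}f(y_{1,n_1}+\cdots+y_{k,n_k})
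\]
exist. For either value of $c$, they are unchanged if each $n_j$ is restricted to $M_{j,c}$ and, for $j>1$, to $n_j>n_{j-1}$. By \eqref{eq:near}, we get $|\xi-f(0)|\leq\eta$ and $|\xi-f(a)|\leq\eta$. Thus $|\phi(\pi(a)v-v)|\leq2\eta$. As $\eta$ and $\phi$ were arbitrary, $\pi(a)v=v$.
\end{proof}

A continuous action of a topological group $G$ on a compact Hausdorff space $X$ is \emph{tame} if no orbit in $C(X)$ contains an $\ell^1$-sequence. Let $\mathrm{RUC}(G)$ be the Banach space of bounded functions $f$ on $G$ for which $g\mapsto f(g^{-1}\,\cdot\,)$ is continuous in the supremum norm. A function $f\in\mathrm{RUC}(G)$ is \emph{tame} if its orbit contains no $\ell^1$-sequence; see \cite{GMaffine,GMmore}. Weakly almost periodic functions are tame, since they belong to $\mathrm{RUC}(G)$ (see \cite{Uspenskij}) and have relatively weakly compact orbits.

\begin{corollary}\label{cor:tame}
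Let $G$ be an $\ell^1$-exotic group, for example $G=\G_r(N)$.
\begin{enumerate}
\item Every weakly continuous representation of $G$ on a Rosenthal space is trivial. This includes reflexive spaces and spaces with separable dual.
\item Every tame action of $G$ on a compact space fixes all points.
\item Every tame function on $G$, and in particular every weakly almost periodic function, is constant.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the definition to the given representation, to the representation on $C(X)$, and to the representation on $\mathrm{RUC}(G)$, respectively.
\end{proof}

Combining our two main theorems with \cite[Theorem 4.2]{CL}, which says that $\G_r(N)$ is a L\'evy group, we obtain a stronger generic conclusion than the extreme amenability of \cite[Theorem 6.4]{MT}.

\begin{corollary}
If $\Gamma$ is as in Theorem \ref{thm:generic}, then its generic completion is L\'evy and $\ell^1$-exotic. In particular, the completion of $\Z$ under a generic invariant metric is a monothetic Polish group with no nonconstant tame function.
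\end{corollary}

\begin{remark}\label{rem:sharp}
The role of $\ell^1$ in Theorem \ref{thm:exotic} is essential. Give $\G_r(N)$ the metric $d(x,y)=\min\{1,p(x-y)\}$ and add a base point at distance $1$ from all other points. Let $V$ be the Lipschitz-free space over the resulting set with the metric $\sqrt d$. Translations, extended to fix the base point, induce linear isometries of $V$. Since $\|\delta_x-\delta_y\|=\sqrt{d(x,y)}$, this embeds $\G_r(N)$ in the linear isometry group of $V$ with the strong operator topology. By a theorem of Kalton \cite[Theorem 4.6]{KaltonHolder}, the free space over the square root of any metric has the Schur property. So every infinite-dimensional closed subspace of $V$ contains $\ell^1$. Corollary \ref{cor:tame}(1) therefore fails if one forbids, in place of $\ell^1$, any space with an infinite-dimensional Rosenthal subspace, such as $c_0$, $\ell^2$ or $L^1[0,1]$.
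\end{remark}

\section{\texorpdfstring{$\Iso(\UU_r)$ is $\ell^1$-exotic}{Iso(Ur) is l1-exotic}}\label{sec:iso}

We use the two standard properties of the Urysohn space $\UU_r$ of diameter $r$. First, every finite metric space of diameter at most $r$ extending a finite subspace of $\UU_r$ embeds in $\UU_r$ over that subspace. Second, every isometry between finite subsets extends to an element of $\Iso(\UU_r)$. This group carries the topology of pointwise convergence.

By \cite[Theorem 5.1]{Niemiec}, the metric space $\G_r(0)$ is isometric to $\UU_r$, and we identify the two. The translations $\tau_g(x)=x+g$ then give a continuous homomorphism $\G_r(0)\to\Iso(\UU_r)$.

\begin{lemma}\label{lem:conjugates}
The products of two conjugates of translations are dense in $\Iso(\UU_r)$.
\end{lemma}

\begin{proof}
Let $(a_1,\ldots,a_n)$ and $(b_1,\ldots,b_n)$ be isometric tuples, each consisting of distinct points. We must find such a product sending each $a_i$ to $b_i$. Let $Z$ be the finite set of all the points $a_i$, $b_i$, $a_i-a_j$ and $b_i-b_j$. Choose a real number $0<D\leq r$ which is at least the diameter of $Z$. There is a point $g$ at distance $D$ from every point of $Z$. There is also a tuple $(c_1,\ldots,c_n)$, isometric to $(a_1,\ldots,a_n)$, all of whose points are at distance $D$ from every point of $Z$.

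For all $i,j$ we have $p(a_j+g-a_i)=D=p(c_j-a_i)$. Hence some $\alpha\in\Iso(\UU_r)$ fixes each $a_i$ and sends each $a_i+g$ to $c_i$. Similarly, some $\beta$ fixes each $b_i$ and sends each $b_i+g$ to $c_i$. Then $(\beta\tau_{-g}\beta^{-1})(\alpha\tau_g\alpha^{-1})$ sends $a_i$ to $b_i$.
\end{proof}

\begin{theorem}\label{thm:iso}
For $r\in\{1,\infty\}$, the group $\Iso(\UU_r)$ is $\ell^1$-exotic. Hence it satisfies all the conclusions of Corollary \ref{cor:tame}.
\end{theorem}

\begin{proof}
In a weakly continuous representation of $\Iso(\UU_r)$, let $v$ be a vector whose orbit contains no $\ell^1$-sequence. By Theorem \ref{thm:exotic}, every vector in this orbit is fixed by all translations. Thus $v$ is fixed by all conjugates of translations. Its stabilizer is a closed subgroup, so it is the whole group by Lemma \ref{lem:conjugates}.
\end{proof}

\end{document}
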